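\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\title{\textbf{Power-type endomorphisms and growth series of automatic groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{conjecture}{Conjecture}

\begin{document}
\maketitle

\begin{abstract}
Hyperbolic groups and virtually abelian groups have rational growth series with respect to every finite generating set. We show that this fails for automatic groups. The group $F_2\times F_2\times\bZ$ and infinitely many braid groups have finite generating sets whose growth series are transcendental, and not even D-finite. The proof starts from a sparse family of relations produced by a power-type endomorphism, as in Bondarenko's work on quaternionic lattices, and converts it into a congruence for the sizes of balls.

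\vspace{0.2cm}\textit{2020 Mathematics Subject Classification}: 20F65, 20F10, 20F36, 05A15, 68Q45
\end{abstract}

\section{Introduction}

A classical argument of Cannon \cite{Cannon} shows that the growth series of a hyperbolic group is a rational function for every finite generating set. The same conclusion holds for virtually abelian groups by Benson \cite{Benson}, and for the integer Heisenberg group by Duchin and Shapiro \cite{DS}. In general, rationality depends on the generators: Stoll \cite{Stoll} proved that the five-dimensional Heisenberg group has both rational and transcendental growth series (see \cite[Chapter~VI]{Harpe} for background).

The theory of automatic groups \cite{Epstein} grew out of Cannon's argument, and it covers hyperbolic and virtually abelian groups, but not Stoll's example. An automatic structure consisting of geodesics gives a rational growth series (see \cite{EIZ}). In this way one gets rational growth for right-angled Artin groups with the standard generators \cite{LMW} and for braid groups with the Garside generators \cite{Charney}. For other generators a regular geodesic normal form may fail to exist, even in a virtually abelian group \cite{NS}, where the growth series is nevertheless rational. This leaves the question whether an automatic group has rational growth for every finite generating set. To our knowledge, no counterexample was known.

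We answer this question in the negative. Recall that a power series is \textit{D-finite} if it satisfies a non-trivial linear differential equation with polynomial coefficients. Rational and algebraic series are D-finite.

\begin{theorem}\label{thm:main}
Let $G$ be the group $F_2\times F_2\times\bZ$, or a braid group $B_m$, $m\geq 5$, such that $m$ or $m-1$ is a power of an odd prime. Then every finite subset of $G$ is contained in a finite generating set whose growth series is not D-finite.
\end{theorem}

The idea comes from the paper of Bondarenko \cite{Bon}. He showed that certain quaternionic lattices are not poly-context-free, by using power-type endomorphisms to find a regular language that meets the word problem in a set of logarithmic growth. We choose the generators so that such sparse relations become shortcuts along an infinite cyclic subgroup. The rest of the group is removed from the count by a symmetry of odd order (see Proposition~\ref{prop:shortcuts}). For Bondarenko's smallest lattice we obtain a group in which the size of the ball of radius $n\geq 2$ is divisible by $3$ unless $n=4\cdot 9^k$. For Theorem~\ref{thm:main} we replace his endomorphism by the endomorphism $x\mapsto x^2$ of a cyclic group.

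Two further ingredients have precedents. Congruences were used by Garrabrant and Pak \cite{GP} to show that a cogrowth series need not be D-finite, and Lemma~\ref{lemma:sparse} is a variant of their criterion. The states of an automaton were encoded by free generators by Lohrey and Steinberg \cite{LS}, and we do the same in Lemma~\ref{lemma:paths}.

Since $F_2\times F_2\times\bZ$ is a right-angled Artin group, we have

\begin{corollary}
There is a biautomatic CAT(0) group whose growth series is rational for one finite generating set and transcendental for another.
\end{corollary}

We do not settle the different question whether every automatic group has rational growth for \textit{some} finite generating set.

\section{Growth series and congruences}

Let $G$ be a group with a finite symmetric generating set $S$. Let $\beta_S(n)$ be the number of elements in the ball of radius $n$, that is, the number of products of at most $n$ generators. The \textit{growth series} is $\sum_{n\geq 0}\beta_S(n)z^n$. Counting spheres instead of balls multiplies it by $1-z$. We write $\mathbf{1}_E$ for the indicator function of a set $E$, and $v_p$ for the $p$-adic valuation.

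\begin{lemma}\label{lemma:sparse}
Let $p$ be an odd prime and let $E=\{e_0<e_1<\ldots\}$ be an infinite set of positive integers with $e_{k+1}-e_k\to\infty$. Suppose that a sequence of integers satisfies
\begin{equation}\label{eqn:congruence}
\beta(n)\equiv -3+2\cdot\mathbf{1}_E(n) \pmod p \qquad \mbox{for all } n\geq 2.
\end{equation}
\begin{enumerate}
\item[1)] The series $\sum\beta(n)z^n$ is not rational.
\item[2)] If $E$ meets every residue class modulo every power of $p$ infinitely often, then the series is not D-finite.
\end{enumerate}
\end{lemma}
\begin{proof}
By Fatou's lemma, a rational series with integer coefficients is a quotient of integer polynomials whose denominator has constant term $1$. Its coefficients are therefore eventually periodic modulo $p$. The function $\mathbf{1}_E$ is not eventually periodic, which proves 1).

Put $u_n=\beta(n)+3$. If the series is D-finite, then so is $\sum u_nz^n$, and there are polynomials $q_0,\ldots,q_d\in\bZ[x]$, not all zero, such that
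\[
q_0(n)u_n+q_1(n)u_{n+1}+\ldots+q_d(n)u_{n+d}=0
\]
for all large $n$ (see \cite{Stanley}). Take an integer $n_0$ such that the $q_i(n_0)$ are not all zero. Let $v=\min_i v_p(q_i(n_0))$, and let the minimum be attained at $i=j$. For $n\equiv n_0\pmod{p^{v+1}}$ all the $q_i(n)$ are divisible by $p^v$, and $v_p(q_j(n))=v$. We can choose such an $n$ arbitrarily large with $n+j\in E$. Then $n+i\notin E$ for the other indices $0\leq i\leq d$, so $u_{n+j}$ is the only one of $u_n,\ldots,u_{n+d}$ that is prime to $p$. The left-hand side of the recurrence has valuation exactly $v$, a contradiction.
\end{proof}

\begin{definition}
A \textit{weighted set} in a group $G$ is a finite family $W$ of pairs $(r,d)\in G\times\{0,1\}$. A \textit{relation} of length $n\geq 1$ is a sequence $(r_1,d_1),\ldots,(r_n,d_n)$ of members of $W$ with $r_1\cdots r_n=1$. Its \textit{weight} is $d_1+\ldots+d_n$. The weighted set is \textit{invariant} under an automorphism $\sigma$ if $(r,d)\in W$ implies $(\sigma(r),d)\in W$.
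\end{definition}

Inverses of the elements $r$ are not allowed in a relation. The following proposition connects relations with growth.

\begin{proposition}\label{prop:shortcuts}
Let $G$ be a finitely generated group, $p$ an odd prime, and $P$ a finite $p$-group of automorphisms of $G$. Assume the following.
\begin{enumerate}
\item[(a)] The subgroup fixed by $P$ is a cyclic group $\langle c\rangle$, conjugation by $c$ belongs to $P$, and there is a homomorphism $\chi:G\to\mathbb{Q}$ with $\chi(c)=1$.
\item[(b)] $W$ is a $P$-invariant weighted set in $\ker\chi$. It has no relations of weight $0$, and it has relations of weight $2$ of every length $n\geq 2$.
\end{enumerate}
Let $E$ be the set of lengths of relations of weight $1$. Then every finite subset of $G$ is contained in a finite symmetric generating set $S$ such that $\beta_S$ satisfies (\ref{eqn:congruence}).
\end{proposition}
\begin{proof}
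Let $S_0$ be a finite symmetric $P$-invariant generating set containing the given subset. Choose a positive multiple $K$ of $p$ such that $\chi(s)\leq K-2$ for all $s\in S_0$, and put
\[
S_1=\{rc^j : (r,d)\in W,\ 0\leq j\leq K-d\},\qquad S=S_0\cup S_1\cup S_1^{-1}.
\]
The set $S$ is $P$-invariant, so $P$ acts on each ball. The non-trivial orbits have size divisible by $p$. Hence $\beta_S(n)$ is congruent modulo $p$ to the number of integers $m$ with $|c^m|_S\leq n$. We determine these integers for $n\geq 2$. By symmetry we may assume $m\geq 0$.

For integers $j_1,\ldots,j_n$ put $J_0=0$ and $J_i=j_1+\ldots+j_i$. Then
\begin{equation}\label{eqn:collect}
(r_1c^{j_1})\cdots(r_nc^{j_n})=r'_1\cdots r'_n\,c^{J_n},\qquad \mbox{where } r'_i=c^{J_{i-1}}r_ic^{-J_{i-1}}.
\end{equation}
Since conjugation by $c$ lies in $P$, we have $(r_i,d_i)\in W$ if and only if $(r'_i,d_i)\in W$.

Let $(r'_1,d_1),\ldots,(r'_n,d_n)$ be a relation of weight $d$. Any $m$ with $0\leq m\leq Kn-d$ is a sum of integers $j_i$ with $0\leq j_i\leq K-d_i$, and (\ref{eqn:collect}) gives $|c^m|_S\leq n$. Thus the ball contains $c^m$ for $0\leq m\leq Kn-2$, and it also contains $c^{Kn-1}$ when $n\in E$.

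Conversely, let $m\geq Kn-1$ and write $c^m$ as a product of at most $n$ generators. We have $\chi\leq K$ on $S_1$ and $\chi\leq K-2$ on $S\setminus S_1$. Therefore the product has exactly $n$ factors, and each of them is of the form $r_ic^{j_i}$ with $(r_i,d_i)\in W$ and $j_i\leq K-d_i$. Applying $\chi$ gives $J_n=m$, so $r'_1\cdots r'_n=1$ by (\ref{eqn:collect}). This is a relation of weight
\[
d_1+\ldots+d_n\leq Kn-m\leq 1.
\]
Its weight cannot be $0$. Hence $m=Kn-1$ and $n\in E$.

The ball therefore contains exactly $2Kn-3+2\cdot\mathbf{1}_E(n)$ powers of $c$. As $p$ divides $K$, we get (\ref{eqn:congruence}).
\end{proof}

\section{The example coming from the lattice $\Gamma_3$}

Our weighted sets will be built from finite directed graphs. In a \textit{graph over a group} $H$, every edge $e$ has an origin $o(e)$, a terminus $t(e)$, a label $h(e)\in H$ and a weight $d(e)\in\{0,1\}$. Loops and multiple edges are allowed. Paths are directed and non-empty. The label of a path is the product of the labels of its edges, and its weight is the sum of their weights.

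\begin{definition}
A closed path is \textit{null} if its label is trivial. A graph is \textit{admissible} if it has no null closed paths of weight $0$.
\end{definition}

A cyclic shift of a null closed path is again null.

Relations of weight $2$ will always come from one auxiliary graph $\cD$. Fix an element $f\in H$ of infinite order. The graph $\cD$ has two vertices $u,v$ and the following edges:
\begin{itemize}
\item a loop at $u$ labeled $f$ and a loop at $v$ labeled $f^{-1}$, both of weight $0$;
\item two edges $u\to v$ labeled $1$ and $f$, and an edge $v\to u$ labeled $1$, all of weight $1$.
\end{itemize}
It is admissible and has no closed paths of weight $1$. The closed paths with labels $f^i\cdot 1\cdot f^{-i}\cdot 1$ and $f^i\cdot f\cdot f^{-i-1}\cdot 1$, $i\geq 0$, are null, have weight $2$, and realize every length $n\geq 2$.

Let $\cA$ be a graph over $H$. Let $Q$ be the vertex set of the disjoint union $\cA\sqcup\cD$, and $F(Q)$ the free group with basis $Q$. To an edge $e$ of this union we assign the element
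\[
\widehat{e}=o(e)\,h(e)\,t(e)^{-1}\in H*F(Q).
\]

\begin{lemma}\label{lemma:paths}
Let $\cA$ be admissible. Suppose that a finite group $P$ acts on a group $G$, and that $R\leq G$ is a copy of $H*F(Q)$ such that the subgroups $\sigma(R)$, $\sigma\in P$, generate their free product. Let $W$ consist of the pairs $(\sigma(\widehat{e}),d(e))$, where $\sigma\in P$ and $e$ is an edge of $\cA\sqcup\cD$. Then $W$ is $P$-invariant, has no relations of weight $0$, and has relations of weight $2$ of every length $n\geq 2$. Its relations of weight $1$ are exactly the sequences $\sigma(\widehat{e}_1),\ldots,\sigma(\widehat{e}_n)$, where $\sigma\in P$ and $e_1\ldots e_n$ is a null closed path of weight $1$ in $\cA$.
\end{lemma}
\begin{proof}
Take one copy of $\cA\sqcup\cD$ for each $\sigma\in P$, and label it in the factor $\sigma(H)$ of the free product $H'$ of the groups $\sigma(H)$. The union is an admissible graph over $H'$. If $Q'$ is its vertex set, then the members of $W$ are the elements $\widehat{e}\in H'*F(Q')$ assigned to its edges.

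Along a path with label $h$ from $o$ to $t$, the product of the elements $\widehat{e}$ equals $oht^{-1}$. So every null closed path gives a relation. In particular, $\cD$ gives the relations of weight $2$.

We claim that every relation contains a null closed path as a consecutive subsequence. Cut the relation into maximal consecutive subsequences that are paths. Its product takes the form
\[
(o_1h_1t_1^{-1})(o_2h_2t_2^{-1})\cdots(o_kh_kt_k^{-1}),\qquad t_i\neq o_{i+1}.
\]
If none of these paths is closed and null, then $o_i\neq t_i$ whenever $h_i=1$. After the trivial $h_i$ are omitted, no cancellation is possible, and the product is non-trivial in $H'*F(Q')$. This proves the claim.

By admissibility, there are no relations of weight $0$. Given a relation of weight $1$, delete from it a null closed path, which necessarily has weight $1$. What remains has trivial product and weight $0$, so it is empty. Hence the relation is itself a null closed path. It lies in one copy of $\cA$, because $\cD$ has no closed paths of weight $1$.
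\end{proof}

Now consider the smallest of the quaternionic lattices of Stix and Vdovina \cite{SV},
\[
\Gamma_3=\langle a,b,x,y\,|\,ax=x^{-1}b,\ ay=y^{-1}b^{-1},\ ay^{-1}=xa^{-1},\ bx=yb^{-1}\rangle.
\]
It is torsion-free and acts freely and cocompactly on a product of two trees. Raising each generator to the ninth power defines an endomorphism of $\Gamma_3$ (see \cite{BK,Bon}). Iterating it on the relator $axb^{-1}x$ gives infinitely many relations of the same shape. Bondarenko \cite[Section~3]{Bon} proved that there are no others: for $i,j,k,l\geq 1$,
\begin{equation}\label{eqn:Bondarenko}
a^ix^jb^{-k}x^l=1 \quad\Longleftrightarrow\quad i=j=k=l=9^s \mbox{ for some } s\geq 0.
\end{equation}

\begin{theorem}\label{thm:lattice}
Let $R=\Gamma_3*F_6$ and $G=(R*R*R)\times\bZ$. There is a finite generating set $S$ of $G$ such that, for $n\geq 2$, the number $\beta_S(n)$ is prime to $3$ if and only if $n=4\cdot 9^s$ for some $s\geq 0$. In particular, the growth series is not rational.
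\end{theorem}
\begin{proof}
Put $(g_1,g_2,g_3,g_4)=(a,x,b^{-1},x)$. Let $\cA$ be the cycle $1\to2\to3\to4\to1$ with a loop attached at each vertex, and label both edges with origin $i$ by $g_i$. The edge $4\to 1$ has weight $1$, and the other edges have weight $0$.

A closed path of weight $0$ is a power of a loop, so $\cA$ is admissible. Up to a cyclic shift, the closed paths of weight $1$ have labels $a^ix^jb^{-k}x^l$ with $i,j,k,l\geq 1$. By (\ref{eqn:Bondarenko}), the lengths of the null ones form the set $E=\{4\cdot 9^s:s\geq 0\}$.

The graph $\cA\sqcup\cD$ has six vertices, so $R=\Gamma_3*F(Q)$. Let $P=\bZ/3$ permute the three copies of $R$ cyclically and fix a generator $c$ of the central factor. The normal form in a free product shows that the fixed subgroup is $\langle c\rangle$. Let $\chi$ be the projection to $\langle c\rangle=\bZ$. Lemma~\ref{lemma:paths} and Proposition~\ref{prop:shortcuts} give $\beta_S(n)\equiv 2\cdot\mathbf{1}_E(n)\pmod 3$ for $n\geq 2$. It remains to apply Lemma~\ref{lemma:sparse}.
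\end{proof}

This group acts freely and cocompactly on a CAT(0) cube complex, so it is biautomatic \cite{NR}. Thus Theorem~\ref{thm:lattice} already answers the question from the introduction.

\section{The group $F_2\times F_2\times\bZ$}

A product of free groups has no relations like (\ref{eqn:Bondarenko}), because its word problem is poly-context-free (see \cite{Bon}). However, if we allow an unbounded number of blocks, we can spell out the iterates of the endomorphism $x\mapsto x^2$ one after another. One free factor checks the odd steps of the computation, and the other checks the even steps. This device is classical in the theory of context-free languages (compare \cite{Flajolet}).

Let $F_2=\langle x,y\rangle$. Let $\cA_0$ be the graph over $F_2\times F_2$ with vertices $1,2,3,4$ and the following edges:
\[
\begin{array}{c|cccc}
\mbox{loop at} & 1 & 2 & 3 & 4\\ \hline
\mbox{label} & (x^2,x^{-1}) & (x^{-1},x) & (x^{-1},1) & (y^{-1},y^{-1})
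\end{array}
\]
\[
\begin{array}{c|ccccc}
\mbox{edge} & 1\to2 & 2\to1 & 1\to3 & 3\to4 & 4\to1\\ \hline
\mbox{label} & (1,y^2) & (y^2,1) & (1,1) & (1,1) & (1,x)
\end{array}
\]
The edge $4\to1$ has weight $1$, and all other edges have weight $0$.

\begin{lemma}\label{lemma:doubling}
\begin{enumerate}
\item[1)] The graph $\cA_0$ is admissible, even if only the first coordinates of the labels are kept.
\item[2)] The lengths of its null closed paths of weight $1$ form the set
\[
E_0=\{6\cdot 2^k+4k : k\geq 0\}.
\]
\item[3)] For every odd prime $p$, the set $E_0$ meets every residue class modulo every power of $p$ infinitely often.
\end{enumerate}
\end{lemma}
\begin{proof}
1) A closed path of weight $0$ is either a power of a loop, or it stays in $\{1,2\}$ and uses the edge $2\to1$. In the first case the first coordinate of its label is clearly non-trivial. In the second case this coordinate has positive exponent sum in $y$.

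2) Shift a closed path of weight $1$ so that it begins with the edge $4\to1$. Suppose that it uses the edge $1\to2$ exactly $k\geq 0$ times. Let $n_0,\ldots,n_k$ be the numbers of loops during its visits to the vertex $1$, and $m_0,\ldots,m_{k-1}$ the numbers of loops during its visits to the vertex $2$. Let $m_k$ and $l$ be the numbers of loops at $3$ and $4$. The two coordinates of the label are
\begin{align*}
&x^{2n_0-m_0}\,y^2\,x^{2n_1-m_1}\,y^2\cdots y^2\,x^{2n_k-m_k}\,y^{-l},\\
&x^{1-n_0}\,y^2\,x^{m_0-n_1}\,y^2\cdots y^2\,x^{m_{k-1}-n_k}\,y^{-l},
\end{align*}
each with $k$ factors $y^2$. The part before $y^{-l}$ is a reduced word. So both coordinates are trivial if and only if $l=2k$ and all the displayed exponents of $x$ vanish, that is, $n_i=2^i$ and $m_i=2^{i+1}$. The length of the path is then
\[
3(2^{k+1}-1)+(2k+3)+2k=6\cdot 2^k+4k.
\]

3) Put $w=2^{p-1}$. The element of $E_0$ with $k=(p-1)s$ is $g(s)=6w^s+4(p-1)s$. Since $w\equiv1\pmod p$, we have $v_p(w^s-w^{s'})>v_p(s-s')$ for $s\neq s'$. Hence $v_p(g(s)-g(s'))=v_p(s-s')$, and $g$ induces a permutation of $\bZ/p^j$ for every $j$.
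\end{proof}

We also need a symmetry of the free group of rank two.

\begin{lemma}\label{lemma:order3}
The group $F_2$ has an automorphism $\alpha$ of order $3$ with trivial fixed subgroup. Moreover, there are free subgroups $R\leq F_2$ of every finite rank such that $R,\alpha(R),\alpha^2(R)$ generate their free product.
\end{lemma}
\begin{proof}
Let $L=\langle s\rangle*\langle t\rangle$, where $s$ and $t$ have order $3$. The kernel $N$ of the homomorphism $L\to\bZ/3$, $s,t\mapsto1$, is torsion-free and has Euler characteristic $-1$. Hence $N\cong F_2$. Let $\alpha$ be conjugation by $s$. The centralizer of $s$ in $L$ is $\langle s\rangle$, so $\alpha$ fixes no non-trivial element of $N$.

The normal closure of $s$ is $\langle s\rangle*M$, where $M=\langle tst^{-1}\rangle*\langle t^2st^{-2}\rangle$. The commutator subgroup of $M$ is a non-abelian free subgroup of $N$, and it contains subgroups $R$ of every finite rank. For each of them $\langle s,R\rangle=\langle s\rangle*R$, which gives the last statement.
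\end{proof}

\begin{proposition}\label{prop:product}
Let $\cA$ be a graph over $F_2\times F_2$ that is admissible with respect to the first coordinates of its labels. Let $E$ be the set of lengths of its null closed paths of weight $1$. Then every finite subset of $F_2\times F_2\times\bZ$ is contained in a finite symmetric generating set $S$ such that
\[
\beta_S(n)\equiv 2\cdot\mathbf{1}_E(n)\pmod 3\qquad\mbox{for all } n\geq 2.
\]
\end{proposition}
\begin{proof}
Let $P$ be generated by $\alpha\times\alpha\times\mathrm{id}$. Its fixed subgroup is the factor $\bZ=\langle c\rangle$, and we take for $\chi$ the projection to this factor. Form $\cD$ with $f=(x,1)$, and write the labels of $\cA\sqcup\cD$ as $(h_1(e),h_2(e))$. Identify $\langle x,y\rangle*F(Q)$ with a subgroup $R$ of the first factor as in Lemma~\ref{lemma:order3}, and identify $\langle x,y\rangle$ with the second factor. Let $W$ consist of the elements
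\[
\Bigl(\alpha^i\bigl(o(e)h_1(e)t(e)^{-1}\bigr),\ \alpha^i\bigl(h_2(e)\bigr),\ 0\Bigr),\qquad i=0,1,2,
\]
with weights $d(e)$. This weighted set is $P$-invariant, and $\cD$ provides relations of weight $2$ of every length $n\geq2$.

Apply Lemma~\ref{lemma:paths} to the first coordinate. It shows that $W$ has no relations of weight $0$. It also shows that a sequence of weight $1$ has trivial first coordinate exactly when $i$ is constant and the edges form a closed path in $\cA$ with trivial $h_1$-label. Such a sequence is a relation if and only if the $h_2$-label is trivial too. So $E$ is the set of lengths of relations of weight $1$, and Proposition~\ref{prop:shortcuts} applies with $p=3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $F_2\times F_2\times\bZ$]
Apply Proposition~\ref{prop:product} to the graph $\cA_0$. By Lemma~\ref{lemma:doubling}, the set $E_0$ satisfies all the assumptions of Lemma~\ref{lemma:sparse}.
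\end{proof}

The same construction gives an analog for growth of the undecidable congruences for cogrowth found by Pak and Soukup \cite{PS}.

\begin{corollary}
There is no algorithm that decides, given a finite generating set $S$ of $F_2\times F_2\times\bZ$, whether $\beta_S(n)$ is divisible by $3$ for all $n\geq 2$.
\end{corollary}
\begin{proof}
Let $(u_i,v_i)$ be an instance of the Post correspondence problem, where $u_i,v_i$ are non-empty positive words in $x,y$. Take two vertices $1,2$. For each $i$ add a loop at $1$ and an edge $1\to2$, both labeled $(u_i,v_i)$. Add loops at $2$ labeled $(x^{-1},x^{-1})$ and $(y^{-1},y^{-1})$. Finally, add an edge $2\to1$ labeled $(1,1)$, and let it be the only edge of weight $1$.

This graph is admissible with respect to the first coordinate. It has a null closed path of weight $1$ if and only if the instance has a solution, and every such path has length at least $2$. The set $S$ in Proposition~\ref{prop:product} is constructed effectively from the graph.
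\end{proof}

\section{Braid groups}

Let $m\geq5$, and let $N\in\{m,m-1\}$ be a power of an odd prime $p$. Then $N\geq 5$. View $B_m$ as the mapping class group of a disc with $N$ punctures equally spaced on a circle, and one more puncture at the center if $N=m-1$. Let $c\in B_m$ be the periodic braid given by the rotation through $2\pi/N$. We use the following known facts (see \cite{FM} for general background).
\begin{enumerate}
\item The braid $z=c^N$ generates the center of $B_m$ and has exponent sum $m(m-1)$. The quotient $B_m/\langle z\rangle$ embeds in the mapping class group of the sphere with $m+1$ punctures.
\item The centralizer of $c$ is $\langle c\rangle$ (see \cite[Section~3]{GW}).
\item Given finitely many pairwise non-isotopic essential simple closed curves on this sphere, the $M$th powers of the Dehn twists about them form, for all large $M$, the standard generating set of a right-angled Artin group. Two generators commute exactly when the curves are disjoint (Koberda \cite{Koberda}).
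\end{enumerate}

Let $P$ be the cyclic group of order $N$ generated by conjugation by $c$. Let $\chi$ be the exponent sum, normalized by $\chi(c)=1$. Then condition (a) of Proposition~\ref{prop:shortcuts} holds.

\begin{lemma}\label{lemma:braids}
There is a subgroup $R\cong(F_2\times F_2)*F_2$ of $\ker\chi$ such that the subgroups $c^iRc^{-i}$, $0\leq i<N$, generate their free product.
\end{lemma}
\begin{proof}
All curves below are essential, and two curves \textit{cross} if their geometric intersection number is positive. The sphere has at least six punctures, so some curve has at least three of them on each side. Choose crossing curves $\gamma_1,\gamma_2$ on one side and crossing curves $\gamma_3,\gamma_4$ on the other. Choose two more curves $\gamma_5,\gamma_6$ that cross each other and all the previous ones.

Let $\gamma$ be a curve in the disc that encloses $N-1$ of the punctures on the circle, and no other puncture. For $i\not\equiv i'\pmod N$, the sets of punctures enclosed by $c^i\gamma$ and $c^{i'}\gamma$ are neither disjoint nor nested. Hence these two curves cross.

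After applying a high power of a pseudo-Anosov class to $\gamma_1,\ldots,\gamma_6$, we may assume that they all cross $\gamma$. Their images under the powers of the Dehn twist $T_\gamma$ then converge to $\gamma$ in the space of projective measured laminations. Replace them by their images under a high power of $T_\gamma$. By continuity of the intersection number, $c^i\gamma_j$ now crosses $c^{i'}\gamma_{j'}$ for all $j,j'$ whenever $i\not\equiv i'\pmod N$. In particular, the $6N$ curves $c^i\gamma_j$ are pairwise non-isotopic.

Let $M$ be a large multiple of $m(m-1)$, and put $\tau_j=T_{\gamma_j}^Mz^{-k_j}$, where the integer $k_j$ is chosen so that $\chi(\tau_j)=0$. The elements $c^i\tau_jc^{-i}$ commute whenever the corresponding curves are disjoint. By Koberda's theorem, their images in $B_m/\langle z\rangle$ satisfy no further relations. So they generate the corresponding right-angled Artin group in $B_m$. This group is the free product of the $N$ conjugates of $R=\langle\tau_1,\ldots,\tau_6\rangle\cong(F_2\times F_2)*F_2$.
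\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for braid groups]
The graph $\cA_0$ is admissible over $H=F_2\times F_2$. The subgroup $R$ from Lemma~\ref{lemma:braids} contains a copy of $H*F(Q)$. By Lemmas~\ref{lemma:paths} and~\ref{lemma:doubling}, we get a weighted set in $\ker\chi$ that satisfies condition (b) of Proposition~\ref{prop:shortcuts} and has $E=E_0$. The proposition gives the congruence (\ref{eqn:congruence}), and the growth series is not D-finite by Lemma~\ref{lemma:sparse}.
\end{proof}

We expect that neither the center nor the symmetry is essential for irrational growth.

\begin{conjecture}
Every cocompact lattice in a product of two regular trees of degree at least three has a finite generating set whose growth series is not rational.
\end{conjecture}

The following examples show where our method stops.

\begin{example}
In Proposition~\ref{prop:shortcuts} conjugation by $c$ has finite order, so a non-trivial power of $c$ is central. The proposition therefore does not apply to $F_2\times F_2$ or to the lattice $\Gamma_3$ itself, since these groups have trivial center.
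\end{example}

\begin{example}
If a weighted set lies in a free group, then its relations of weight $1$ form a context-free language. By Parikh's theorem (see \cite{Ginsburg}), the set $E$ of their lengths is eventually periodic, and the congruence (\ref{eqn:congruence}) is no obstruction to rationality. This is the case for $F_2\times\bZ$ and for $B_3$, where $\ker\chi$ is free.
\end{example}

\end{document}
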